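\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=false,pdfborder={0 0 0}]{hyperref}

\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}
\theoremstyle{definition}
\newtheorem{Def}[prop]{Definition}
\newtheorem{exa}[prop]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\ph}{\varphi}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{Natural boundaries of KAM curves}
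\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Numerical studies going back to Greene--Percival and Berretti--Chierchia indicate that the function which parametrises a KAM curve of the standard map has a natural boundary, both in the complex angle and in the complex perturbation parameter. We prove both statements, for all standard-like maps defined by a real trigonometric polynomial. In particular, for all angles outside a set of zero capacity, the Lindstedt series has one and the same Riemann surface, and this surface lies over a bounded region of the plane.

We also discuss generalised continuation. There is no holomorphic pseudocontinuation in the angle. In the multiplier, the unit circle, which Borel's monogenic continuation is known to cross, cannot be reached by ordinary continuation at any fixed non-zero value of the parameter.
\end{abstract}

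\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Once a perturbation series has been shown to converge, the next question is how far its sum extends. In problems with small divisors, the continuation is expected to end on a natural boundary. For linear problems this can be read off an explicit formula: the solution of the cohomological equation $f(qw)-f(w)=G(w)$ is, as a function of~$q$, a series of simple poles placed at the roots of unity \cite{MS}. Sauzin and Tiozzo \cite{ST} studied such series through the right limits of Breuer and Simon \cite{BS}, and showed how to cross the resulting natural boundary (see \cite{RS} for the general subject). But the cohomological equation is only a linear model. In the nonlinear problems for which it stands, there is no formula to display the singularities.

In this paper we treat the basic nonlinear problem, that of the invariant curves of the \emph{standard-like maps}
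\[
F_\eps(x,y)=\big(x+y+\eps g(x),\;y+\eps g(x)\big),
\]
where $g$ is a non-zero real trigonometric polynomial with zero mean. The standard map is the case $g=\sin$. An invariant curve with frequency~$\om$ is described by a $2\pi$-periodic solution of
\begin{equation}\label{eqinv}
u(\theta+\om)-2u(\theta)+u(\theta-\om)=\eps\,g\big(\theta+u(\theta)\big).
\end{equation}
For Diophantine~$\om$, KAM theory guarantees the convergence, for small~$\eps$, of the formal solution $u(\theta,\eps)=\sum_{k\ge1}u_k(\theta)\eps^k$, called the \emph{Lindstedt series}.

In 1981, Greene and Percival \cite{GP} found that $u$ seems to be analytic in~$\theta$ on a strip whose edges are natural boundaries. In 1990, Berretti and Chierchia \cite{BC} computed Pad\'e approximants for the standard map with the golden mean frequency. They found a natural boundary in the $\eps$-plane as well, close to the circle whose radius is the breakdown threshold $0.97\ldots$ Both observations were extended to other trigonometric polynomials in \cite{BCCF}, and were pursued in \cite{FL,LT,BFG} among other works.

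To our knowledge, neither has been proved for any map or frequency. The rigorous results concern the radius of convergence \cite{Da,BG}, the holomorphic dependence on the data near the integrable case \cite{CMS,He}, and the non-existence of \emph{real} invariant circles for large~$\eps$ \cite{Ma,MP}. None of this prevents the Lindstedt series from being continued around the breakdown threshold through complex values of~$\eps$, and from there to the whole plane minus a discrete set. Our main result is that this cannot happen.

\begin{thm}\label{thmintro1}
Let $\om$ be Diophantine. There are a bounded domain $\Omega\ni0$ and a set $E\subset\R$ of zero logarithmic capacity such that, for every $\theta\in\R\setminus E$, the points which can be reached by analytic continuation of $\sum u_k(\theta)\eps^k$ along arbitrary paths are exactly those of~$\Omega$. Thus $\partial\Omega$ is a natural boundary, independent of~$\theta$, and it surrounds the origin. For the standard map, $\Omega\subset\{|\eps|<32\}$.
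\end{thm}

A more precise form is Theorem~\ref{thmmain}. Its proof uses the corresponding result in the angle, which requires neither a smallness condition nor a Diophantine condition.

\begin{thm}\label{thmintro2}
Let $\om/2\pi$ be a real irrational number and let $\eps\in\C\setminus\{0\}$. Every real-analytic periodic solution of~\eqref{eqinv} extends holomorphically to a horizontal strip of finite width, both edges of which are natural boundaries.
\end{thm}

There are three ingredients. First, the recurrence of the rotation, which also underlies the renascent right limits of \cite{ST}, makes $u(\theta+\om)$ an implicit function of two nearby values of~$u$. This propagates regularity along horizontal lines (Theorem~\ref{thmprop}). Second, the growth of~$g$ in the imaginary direction gives a bound on~$u$ in terms of the width of its strip (Proposition~\ref{propapriori}). Third, we prove a converse KAM theorem in the complex domain (Theorem~\ref{thmconverse}). The real theory relies on order and on Birkhoff's graph theorem, which are not available there; we count the large oscillations of the curve instead.

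We also consider the multiplier $q=\ee^{\I\om}$, and obtain a nonlinear counterpart of the natural boundary of the cohomological equation (Theorem~\ref{thmfreq}).

The finer features seen in the computations remain open. We do not determine the shape of~$\Omega$, nor whether the continuation is single-valued, nor whether $\partial\Omega$ passes through the real breakdown threshold. The constant~$32$ is certainly far from optimal.

\section{Invariant curves and their continuation}

\subsection{Preliminaries}

We write $\T=\R/2\pi\Z$, and ``periodic'' means $2\pi$-periodic. A real number~$\om$ is \emph{non-resonant} if $\om/2\pi\notin\Q$. The open disc with centre~$c$ and radius~$r$ is $D(c,r)$, and
\[
S(a,b)=\{\theta\in\C\mid a<\IM\theta<b\},\qquad S_\eta=S(-\eta,\eta).
\]
We denote by $\B_\eta$ the Banach algebra of bounded holomorphic periodic functions on~$S_\eta$, and by $\hat u_n$ the Fourier coefficients of~$u$. Real-analytic functions on~$\R$ may take complex values. Except in Section~\ref{secrec}, $g$ is a non-zero real trigonometric polynomial with zero mean.

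We write $\Delta_\om u$ for the left-hand side of~\eqref{eqinv}, and we always set $x(\theta)=\theta+u(\theta)$. Equation~\eqref{eqinv} says that the map $K(\theta)=\big(x(\theta),x(\theta)-x(\theta-\om)\big)$ satisfies $F_\eps(K(\theta))=K(\theta+\om)$.

For non-resonant~$\om$, the Lindstedt series is the unique formal solution $\sum_{k\ge1}u_k\eps^k$ whose coefficients are trigonometric polynomials with zero mean.

\begin{Def}
A non-resonant~$\om$ is \emph{admissible} if the Lindstedt series has a positive radius of convergence in~$\B_\eta$ for some $\eta>0$.
\end{Def}

Diophantine frequencies are admissible (see for instance \cite[Theorem~1]{CMS}). For the standard map, so are all Bryuno frequencies \cite{BG}.

A set is \emph{polar} if it is contained in a Borel set of zero logarithmic capacity. Polar sets have Hausdorff dimension zero, and a countable union of polar sets is polar. We shall use the following classical result of Hartogs, Brelot and Cartan \cite[Theorem~3.4.3]{Ra}.

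\begin{thm}\label{thmHBC}
Let $(\ph_k)$ be subharmonic functions on a domain $V\subset\C$, locally uniformly bounded above. Let $\ph=\limsup\ph_k$, and let $\ph^*$ be its upper semicontinuous regularisation.
\begin{enumerate}[(i)]
\item The function $\ph^*$ is subharmonic (or identically $-\infty$), and $\ph=\ph^*$ outside a polar set.
\item If $\ph\le C$ on~$V$ and $C'>C$, then on each compact subset of~$V$ one has $\ph_k\le C'$ for all large~$k$.
\end{enumerate}
\end{thm}

\subsection{Continuation along paths}

We need to compare the continuation of a function-valued power series with that of its values at a point.

\begin{Def}\label{defelement}
\begin{enumerate}[(i)]
\item An \emph{element} centred at~$c$ is a series $U=\sum_{k\ge0}a_k(z-c)^k$ which, for some $\eta>0$, has coefficients in~$\B_\eta$ and a positive radius of convergence in that space. Its \emph{radius} $R(U)$ is the supremum over~$\eta$ of these radii. In this setting we put $\Theta=\R$.
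\item An \emph{entire element} is a series of the same form which converges in every~$\B_\eta$ on a disc $D(c,r)$ independent of~$\eta$. When we work with entire elements, $R(U)$ denotes the largest such~$r$, and we put $\Theta=\C$.
\end{enumerate}
In both settings, $U(\theta)$ is the scalar series $\sum a_k(\theta)(z-c)^k$, and $E(U)$ is the set of all $\theta\in\Theta$ for which the radius of convergence of $U(\theta)$ exceeds $R(U)$.
\end{Def}

An element of either kind can be re-expanded about any point of its disc, so it makes sense to continue it along a path. If $U$ can be continued along~$\gamma$, then so can every $U(\theta)$ with $\theta\in\Theta$. Here is a criterion for the converse.

\begin{lem}\label{lempath}
In either setting, suppose that $E(U)$ is polar for every element~$U$ obtained by continuation of~$U_0$. Then there is a polar set $E\subset\Theta$ such that, for $\theta\in\Theta\setminus E$, the series $U_0(\theta)$ and~$U_0$ can be continued along exactly the same paths.
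\end{lem}

\begin{proof}
Each continuation of~$U_0$ centred at a point of $\Q+\I\Q$ can be obtained along a polygonal path whose vertices, after the first, lie in $\Q+\I\Q$. Hence there are countably many of them. Let $E$ be the union of the corresponding sets $E(U)$.

Suppose that $\theta\notin E$ and that $U_0(\theta)$ can be continued along $\gamma\colon[0,1]\to\C$, while $U_0$ cannot. The set of~$t$ such that $U_0$ can be continued along $\gamma_{|[0,t]}$ is then of the form $[0,t_*)$. For times near~$t_*$, the scalar continuation is given by one function~$f$, holomorphic in a disc $D(\gamma(t_*),4s)$. Take $t<t_*$ so close to~$t_*$ that this holds on $[t,t_*]$, and that $\gamma([t,t_*])\subset D(\gamma(t_*),s)$.

Re-expand the element obtained at time~$t$ about a nearby point $c\in\Q+\I\Q$ lying in $D(\gamma(t_*),s)$, and call the result~$U$. Then $U(\theta)$ is the Taylor series of~$f$ at~$c$, whose radius is at least~$3s$. Since $\theta\notin E(U)$, we get $R(U)\ge3s$. Thus $U$ continues~$U_0$ up to time~$t_*$ inclusive, a contradiction.
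\end{proof}

\section{The natural boundary in the angle}

\subsection{Recurrence and analytic continuation}\label{secrec}

If both components of~$K$ are regular at a point, then the dynamics spreads this regularity along a horizontal line. This is the usual reason for expecting a natural boundary. It does not apply to~$u$ alone, because the singularities of $u(\theta+\om)$ and $u(\theta-\om)$ could cancel in~\eqref{eqinv}. The next theorem excludes such a cancellation. Its proof is in the spirit of Julia's work on implicit functions defined by entire relations \cite{Ju}.

\begin{thm}\label{thmprop}
Let $g$ be any entire periodic function, let $\eps\in\C$, and let $\om$ be non-resonant. Let $u$ be a holomorphic periodic solution of~\eqref{eqinv} on $S(a,b)$, with $b<\infty$. If $u$ extends holomorphically to a neighbourhood of one point of the line $\IM\theta=b$, then it extends to $S(a,b')$ for some $b'>b$. The same holds for the lower edge.
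\end{thm}

\begin{proof}
Define entire functions $X_n(x_0,x_1)$ by
\[
X_0=x_0,\qquad X_1=x_1,\qquad X_{n+1}=2X_n-X_{n-1}+\eps g(X_n).
\]
Set $y(\theta)=x(\theta+\om)$. By induction on $n\ge0$,
\begin{gather}
x(\theta+n\om)=X_n\big(x(\theta),y(\theta)\big),\qquad\theta\in S(a,b),\label{eqiter}\\
X_n(x_0,x_1+2\pi)=X_n(x_0,x_1)+2\pi n.\label{eqtwist}
\end{gather}
For a disc~$D$ centred on the line $\IM\theta=b$, we write $D^-$ for its open lower half, and ``diameter'' means its horizontal diameter.

Suppose that $x$ extends to $D(\theta_0,2r)$, with $\IM\theta_0=b$ and $2r<b-a$. Choose integers $m\ge1$ and~$p$ such that $\delta=m\om-2\pi p$ satisfies $|\delta|<r$. With $D=D(\theta_0,r)$, the function
\[
H(\theta,w)=X_m\big(x(\theta),w\big)-x(\theta+\delta)-2\pi p
\]
is holomorphic on $D\times\C$. By~\eqref{eqiter}, $H(\theta,y(\theta))=0$ on~$D^-$. By~\eqref{eqtwist}, none of the functions $H(\theta,\cdot)$ vanishes identically.

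There are a point~$\theta_1$ of the diameter of~$D$ and a sequence in~$D^-$ tending to~$\theta_1$ along which $y$ has a finite limit~$w_1$. Indeed, otherwise $1/y$ would be holomorphic in a smaller half-disc and would tend to~$0$ on its diameter; by Schwarz reflection it would vanish identically, which is absurd. By continuity, $H(\theta_1,w_1)=0$.

The Weierstrass preparation theorem gives discs $D_1\subset D$ and~$W$, centred at $\theta_1$ and~$w_1$, with two properties. First, $H$ has no zero on $D_1\times\partial W$. Second, away from a discrete subset of~$D_1$, the zero set of~$H$ in $D_1\times W$ is locally a finite union of disjoint graphs of holomorphic functions of~$\theta$.

The set $y(D_1^-)$ is connected, meets~$W$ and avoids~$\partial W$, so it lies in~$W$. Take a small disc~$D_2$ centred at a point of the diameter of~$D_1$ outside the discrete set. On the connected set~$D_2^-$, the function~$y$ coincides with one of the above holomorphic functions. Hence $y$ extends to~$D_2$.

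Now~\eqref{eqiter} extends~$u$ to each disc $D_2+n\om+2\pi k$, with $n\ge0$ and $k\in\Z$. These discs have the same radius and their centres are dense in the line, so they cover a strip around it. The extensions agree on overlaps, since each overlap is connected and meets $S(a,b)$. The lower edge is treated in the same way.
\end{proof}

\begin{exa}
The semi-standard map of \cite{GP} corresponds to $g(x)=\I\ee^{\I x}$. Its Lindstedt series has the form $\Phi(\eps\ee^{\I\theta})$, where $\Phi$ is a power series in one variable. For every Bryuno frequency, the radius of convergence of~$\Phi$ is positive and finite \cite{Da}. By Theorem~\ref{thmprop}, its circle of convergence is a natural boundary.
\end{exa}

\subsection{An a priori estimate}

We return to the case where $g$ is a real trigonometric polynomial.

\begin{prop}\label{propapriori}
For every $\kappa>0$ there is a constant $M(\kappa)$, depending only on $\kappa$ and~$g$, with the following property. Let $\om\in\R$, $|\eps|\ge\kappa$ and $b-a>\kappa$, where $a$ and~$b$ may be infinite. If $u$ is a holomorphic periodic solution of~\eqref{eqinv} on $S(a,b)$, then for all $t\in(a,b)$
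\[
\sum_{n\neq0}|\hat u_n|^2\ee^{-2nt}\le M(\kappa)^2
\qquad\text{and}\qquad
|t+\IM\hat u_0|\le M(\kappa).
\]
In particular, $a$ and~$b$ are finite.
\end{prop}

\begin{proof}
Since $g$ is real and non-constant, it grows exponentially as $\IM z\to+\infty$ and as $\IM z\to-\infty$. So there is $A>0$ such that
\begin{equation}\label{eqgrowth}
|\IM z|\le A+\log\big(\ee+|g(z)|\big),\qquad z\in\C.
\end{equation}
Let $\|\cdot\|_t$ be the $L^2$ norm over one period of the line $\IM\theta=t$, for the normalised measure, and let
\[
N_\pm(t)=\Big(\sum_{\pm n>0}|\hat u_n|^2\ee^{-2nt}\Big)^{1/2}.
\]
Each point of $(a,b)$ lies in an interval $[t_1,t_2]\subset(a,b)$ of length~$\kappa$. Fix such an interval and put $P=\max\big(N_+(t_1),N_-(t_2)\big)$, which is finite. Then $N_\pm\le P$ on $[t_1,t_2]$, and
\begin{equation}\label{eqdecay}
N_+(t_2)\le\ee^{-\kappa}P,\qquad N_-(t_1)\le\ee^{-\kappa}P.
\end{equation}

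Let $t\in[t_1,t_2]$. By~\eqref{eqinv}, $\|g\circ x\|_t=\|\Delta_\om u\|_t/|\eps|\le 6P/\kappa$. The function $s\mapsto\log^2(\ee+s)$ is increasing and concave on $[0,\infty)$. Hence~\eqref{eqgrowth} and Jensen's inequality give
\[
\|\IM x\|_t\le\ell,\qquad\text{where }\ell=A+\log(\ee+6P/\kappa).
\]
On the other hand, Parseval's identity gives
\[
\|\IM x\|_t^2=(t+\IM\hat u_0)^2+\frac12\sum_{n>0}\big|\hat u_n\ee^{-nt}-\overline{\hat u_{-n}}\,\ee^{nt}\big|^2 .
\]
Therefore $|t+\IM\hat u_0|\le\ell$ and $|N_+(t)-N_-(t)|\le\sqrt2\,\ell$.

Apply the last inequality at~$t_1$ if $P=N_+(t_1)$, and at~$t_2$ otherwise. Together with~\eqref{eqdecay}, it yields
\[
(1-\ee^{-\kappa})P\le\sqrt2\,\big(A+\log(\ee+6P/\kappa)\big).
\]
This bounds~$P$, and then~$\ell$, in terms of $A$ and~$\kappa$.
\end{proof}

\subsection{The maximal strip and pseudocontinuation}

The following statement contains Theorem~\ref{thmintro2}.

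\begin{thm}\label{thmangle}
Let $\om$ be non-resonant and $\eps\neq0$. Let $u$ be a real-analytic periodic solution of~\eqref{eqinv}, and let $S(a,b)\supset\R$ be the largest strip to which it extends holomorphically.
\begin{enumerate}[(i)]
\item The numbers $a$ and~$b$ are finite, and both edges of the strip are natural boundaries for~$u$.
\item The $L^2$ means of~$u$ on horizontal lines are bounded throughout the strip. In particular, $u$ has non-tangential limits almost everywhere on the edges.
\item No holomorphic periodic function on a strip $S(b,b')$ has almost everywhere the same non-tangential limits as~$u$ on the line $\IM\theta=b$. The same holds for the lower edge.
\end{enumerate}
\end{thm}

\begin{proof}
Parts (i) and~(ii) follow from Proposition~\ref{propapriori} and Theorem~\ref{thmprop}.

Suppose that $\tilde u$ is a function as in~(iii). Then $\Delta_\om\tilde u-\eps g\circ(\id+\tilde u)$ is holomorphic in $S(b,b')$ and has non-tangential limit~$0$ almost everywhere on the line $\IM\theta=b$. It vanishes identically, by the Lusin--Privalov uniqueness theorem \cite[Chapter~III]{Ko}. So Proposition~\ref{propapriori} applies to~$\tilde u$, whose $L^2$ means are therefore bounded too.

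Hence $u$ and~$\tilde u$ both converge in~$L^2$ to their common boundary function, and they have the same expansion in powers of~$\ee^{\I\theta}$. This expansion converges on $S(a,b')$, contrary to the maximality of~$b$.
\end{proof}

\begin{rem}
By~(ii), the edges are not strong natural boundaries in the sense of \cite{BS}. This differs from the linear examples of \cite{ST}, where the natural boundary is always strong.
\end{rem}

We shall use these results in the following form.

\begin{cor}\label{corlocal}
Let $\om$, $\eps$ and~$u$ be as in Theorem~\ref{thmangle}, with $\hat u_0=0$. Suppose that, for some $\theta_0\in\R$, the restriction of~$u$ to $(\theta_0-\sigma,\theta_0+\sigma)$ extends holomorphically to $D(\theta_0,\sigma)$. If $0<\kappa\le\min(|\eps|,\sigma)$, then
\[
|\hat u_n|\le M(\kappa)\,\ee^{-\sigma|n|},\qquad n\in\Z.
\]
\end{cor}

\begin{proof}
The extension agrees with~$u$ on the convex set $D(\theta_0,\sigma)\cap S(a,b)$. If $b<\sigma$, then $u$ would be regular at $\theta_0+\I b$, contrary to Theorem~\ref{thmangle}(i). So $b\ge\sigma$, and likewise $a\le-\sigma$. Now let $t\to\pm\sigma$ in Proposition~\ref{propapriori}.
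\end{proof}

\section{Natural boundaries in the parameters}

\subsection{The Lindstedt series}

Fix an admissible~$\om$. The Lindstedt series is then an element centred at~$0$, in the variable~$\eps$.

\begin{Def}
A \emph{KAM path} is a path starting at~$0$ along which this element can be continued. The \emph{KAM domain}~$\Omega$ is the set of endpoints of all KAM paths.
\end{Def}

The set~$\Omega$ is open and connected. The map $u\mapsto g\circ(\id+u)$ is holomorphic on the whole of $C(\T)$, so equation~\eqref{eqinv} and the condition $\hat u_0=0$ persist under continuation. Thus the sum of any continued element is, at each point~$\eps$ of its disc, a real-analytic solution of~\eqref{eqinv} with zero mean.

We introduce the constant
\[
c_g=\inf\{\diam g(\Gamma)\mid \Gamma\text{ is a path in }\C\text{ with }\diam\Gamma\ge2\pi\}.
\]
We shall see in Lemma~\ref{lemcg} that $c_g>0$ and that $c_{\sin}>1.6$. Theorem~\ref{thmintro1} is therefore contained in the following result.

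\begin{thm}\label{thmmain}
Let $\om$ be admissible.
\begin{enumerate}[(i)]
\item The KAM domain~$\Omega$ is contained in the disc $\{|\eps|<16\pi/c_g\}$.
\item There is a polar set $E\subset\R$ such that, for $\theta\in\R\setminus E$, the series $\sum u_k(\theta)\eps^k$ can be continued along a path if and only if that path is a KAM path.
\end{enumerate}
\end{thm}

We postpone the proof to Section~\ref{secproof}. It follows that the series $\sum u_k(\theta)\eps^k$ with $\theta\notin E$ all have the same radius of convergence, and that none of their branches can be continued to a point of~$\partial\Omega$. Since $\Omega$ is a bounded domain, $\partial\Omega$ contains a continuum which separates $0$ from~$\infty$.

An exceptional set is necessary: if $g$ is odd, then $u(\theta,\eps)=0$ for all $\theta\in\pi\Z$.

Nothing is gained by allowing less regular functions of~$\theta$.

\begin{cor}\label{corL1}
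If the Lindstedt series can be continued along~$\gamma$ as a holomorphic function with values in $L^1(\T)$, then $\gamma$ is a KAM path.
\end{cor}

\begin{proof}
The continuation is given by a finite chain of series $\sum_k a_{j,k}(\eps-c_j)^k$ with $\sum_k\|a_{j,k}\|_{L^1}r_j^k<\infty$. For almost every~$\theta$, each scalar series $\sum_k a_{j,k}(\theta)(\eps-c_j)^k$ converges in $D(c_j,r_j)$. For almost every~$\theta$, consecutive series also agree on a countable dense subset of the overlap of their discs, hence on the whole overlap. Choose such a~$\theta$ outside~$E$ and apply Theorem~\ref{thmmain}(ii).
\end{proof}

For the standard map and large real~$\eps$, the invariant curve is replaced by a Cantor set, with a discontinuous parametrisation which can be constructed from the limit $\eps=\infty$ \cite{AA}. Corollary~\ref{corL1} shows that no detour through complex values of~$\eps$ joins the two regimes analytically.

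\subsection{Isolated singularities}

The points of~$\Omega$ need not be regular for every branch; see \cite{LT} for a discussion of branch points. However, poles and isolated essential singularities do not occur.

\begin{prop}\label{propremov}
Let $D$ be a disc not containing~$0$, and let $P$ be a relatively closed polar subset of~$D$. Suppose that continuation along KAM paths gives a single-valued branch~$u$ on $D\setminus P$. Then this branch extends to all of~$D$.
\end{prop}

\begin{proof}
The functions $\psi_n(\eps)=\frac1n\log\max\big(|\hat u_n(\eps)|,|\hat u_{-n}(\eps)|\big)$, $n\ge1$, are subharmonic on $D\setminus P$. Locally they satisfy $\psi_n\le C/n-\eta$ for some $C,\eta>0$. So $\psi^*=(\limsup\psi_n)^*$ is subharmonic and negative.

Being bounded above, $\psi^*$ extends subharmonically to~$D$ \cite[Theorem~3.6.1]{Ra}. The extension is negative, by the maximum principle. On any disc $D'\Subset D$ we therefore have $\psi^*\le-\sigma$ for some $\sigma>0$.

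Thus $u(\cdot,\eps)$ is holomorphic in~$S_\sigma$ for all $\eps\in D'\setminus P$. Corollary~\ref{corlocal} gives $|\hat u_n(\eps)|\le M\ee^{-\sigma|n|}$ there, with a uniform~$M$. Closed polar sets are removable for bounded holomorphic functions, so each~$\hat u_n$ extends to~$D'$ with the same bound. The Fourier series is then holomorphic on~$D'$ with values in~$\B_{\sigma/2}$.
\end{proof}

The same proof applies after a substitution $\eps=\eps_0+z^m$. Hence an isolated singularity $\eps_0\neq0$ at which finitely many branches are permuted is an algebraic branch point, and the solution remains analytic in~$\theta$ at that point.

\subsection{The multiplier and monogenic regularity}

We now fix $\eps\neq0$, of arbitrary size, and let $q=\ee^{\I\om}$ vary in the complex plane. In terms of Fourier coefficients, equation~\eqref{eqinv} reads
\begin{equation}\label{eqfourier}
(1-q^{|n|})^2\,\hat u_n=\eps\,q^{|n|}\,\hat G_n,\qquad n\in\Z,\qquad\text{where }G=g\circ(\id+u).
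\end{equation}

Let $L_q$ be the operator which multiplies the $n$th Fourier coefficient by $q^{|n|}(1-q^{|n|})^{-2}$ for $n\neq0$, and by~$0$ for $n=0$. If $0<r<\ee^{-h}<1$, it is a bounded operator from $\B_\eta$ to~$\B_{\eta+h}$, depending holomorphically on $q\in D(0,r)$, and $L_0=0$. The implicit function theorem in~$\B_1$ gives a unique holomorphic germ $q\mapsto u(\cdot,q)$ at $q=0$ which solves $u=\eps L_q\,g\circ(\id+u)$. Iterating this equation shows that the germ is an entire element.

It also satisfies~\eqref{eqfourier} for $n=0$. Indeed, for small $q\neq0$ we have $\Delta_\om u=\eps(G-\hat G_0)$. Multiply this by $1+u'$ and integrate over a period. The left-hand side gives~$0$ because the symbol of~$\Delta_\om$ is even in~$n$ and vanishes at $n=0$. The term containing~$G$ gives~$0$ because $g$ has zero mean. Hence $\hat G_0=0$.

Carminati, Marmi and Sauzin \cite{CMS} proved that, for small~$\eps$, this solution has a monogenic continuation in the sense of Borel, which crosses the unit circle at Diophantine points. They also showed that the circle is a natural boundary for it, regarded as a function of~$q$ whose values are functions of $(\theta,\eps)$. The next theorem concerns a single value of~$\eps$ and of~$\theta$, and all the branches.

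\begin{thm}\label{thmfreq}
For every $\eps\neq0$ there is a polar set $E\subset\C$ such that, for $\theta\notin E$, the germ $q\mapsto u(\theta,q)$ cannot be continued along any path from~$0$ to a point of the unit circle.
\end{thm}

\begin{proof}
Let $U=\sum a_k(q-c)^k$ be any entire element, and set $\ph_k=\frac1k\log|a_k|$. These functions are subharmonic and locally uniformly bounded above on~$\C$, and $\ph=\limsup\ph_k$ satisfies $\ph\le-\log R(U)$. Thus $\ph^*$ is bounded above on~$\C$, and so it is a constant $C\ge-\infty$.

By Theorem~\ref{thmHBC}(ii) and periodicity, $R(U)\ge\ee^{-C}$. By Theorem~\ref{thmHBC}(i), the radius of convergence of $U(\theta)$ equals $\ee^{-C}$ outside a polar set. Hence $E(U)$ is polar, and Lemma~\ref{lempath} provides a polar set~$E$.

Suppose that, for some $\theta\notin E$, the scalar germ could be continued to $q=\ee^{\I\om}$ with $\om$ real. Then so could the entire element. Equation~\eqref{eqfourier} persists under continuation, so we would obtain an entire periodic solution of~\eqref{eqinv}. This contradicts Proposition~\ref{propapriori}.
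\end{proof}

\section{Proof of Theorem~\ref{thmmain}}\label{secproof}

\subsection{The KAM domain is bounded}

We first show that $g$ cannot shrink a large path too much, wherever that path lies in the complex plane.

\begin{lem}\label{lemcg}
One has $c_g>0$. Moreover, $c_{\sin}\ge1-\cos(\pi/\sqrt2)>1.6$.
\end{lem}

\begin{proof}
Let $d$ be the degree of~$g$. Suppose that there are paths~$\Gamma_j$ with $\diam\Gamma_j\ge2\pi$ and $\diam g(\Gamma_j)\to0$. Pick $z_j\in\Gamma_j$ and set
\[
h_j(z)=\ee^{-d|\IM z_j|}\big(g(z_j+z)-g(z_j)\big).
\]
These are trigonometric polynomials of degree~$d$ with bounded coefficients. In each of them, one of the two extreme coefficients has modulus $|\hat g_d|\neq0$. Along a subsequence, they converge locally uniformly to a non-constant function~$h$.

Choose $r\in(0,1)$ such that $h$ has no zero on $|z|=r$. Since $\Gamma_j$ meets the circle $|z-z_j|=r$, we get
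\[
\diam g(\Gamma_j)\ge\min_{|z|=r}|h_j(z)|\longrightarrow\min_{|z|=r}|h(z)|>0,
\]
a contradiction.

For $z=s+\I t$ one has $|\sin z\pm1|=\cosh t\pm\sin s$. So $\sin s$ and $\cosh t$ are $1$-Lipschitz functions of $\sin z$. On a path of diameter at least~$2\pi$, either $s$ or~$t$ takes all the values in an interval of length $\sqrt2\,\pi$. In the first case, the interval contains an extremum of the sine and a point at distance $\pi/\sqrt2$ from it, so $\sin s$ varies by at least $1-\cos(\pi/\sqrt2)$. In the second case, $\cosh t$ varies by at least $\cosh(\pi/\sqrt2)-1$, which is larger.
\end{proof}

Part~(i) of Theorem~\ref{thmmain} follows from the next result, applied with $\tau(\theta)=\theta+\om$.

\begin{thm}[Converse KAM theorem in the complex domain]\label{thmconverse}
Let $\tau\colon\R\to\R$ be a lift of an orientation-preserving homeomorphism of~$\T$. Let $x\colon\R\to\C$ be continuous, with $x(\theta+2\pi)=x(\theta)+2\pi$, and suppose that for some $\eps\in\C$
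\begin{equation}\label{eqtau}
x\circ\tau-2x+x\circ\tau^{-1}=\eps\,g\circ x .
\end{equation}
Then $|\eps|<16\pi/c_g$.
\end{thm}

\begin{proof}
By an \emph{interval} we mean a compact interval of~$\R$ whose length is positive and at most~$2\pi$. A \emph{packing} is a finite family of intervals whose interiors are pairwise disjoint modulo~$2\pi$. The images of a packing under $\tau$ and~$\tau^{-1}$ are again packings.

Call an interval~$I$ \emph{long} if $\diam x(I)\ge2\pi$. The interval $[0,2\pi]$ is long. By uniform continuity, the lengths of long intervals are bounded below. So there is a packing $I_1,\dots,I_N$ by long intervals for which $N$ is maximal, and $1\le N<\infty$.

For an interval~$J$, let $n(J)$ be the largest number of long subintervals of~$J$ with disjoint interiors. We claim that
\begin{equation}\label{eqdiam}
\diam x(J)<2\pi\big(n(J)+1\big).
\end{equation}
Otherwise there are $s<t$ in~$J$ with $|x(t)-x(s)|\ge2\pi(n(J)+1)$. For $0\le j\le n(J)+1$, let $s_j$ be the first time in $[s,t]$ at which $|x(s_j)-x(s)|=2\pi j$. Then the $n(J)+1$ intervals $[s_{j-1},s_j]$ are long, contrary to the definition of $n(J)$.

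Let $J_1,\dots,J_N$ be any packing with $N$ members. The maximality of~$N$ gives $\sum_i n(J_i)\le N$. Hence, by~\eqref{eqdiam},
\begin{equation}\label{eqpack}
\sum_{i=1}^N\diam x(J_i)<4\pi N.
\end{equation}

Each $I_i$ is long, so $\diam g(x(I_i))\ge c_g$. By~\eqref{eqtau},
\[
|\eps|\,c_g\le\diam x(\tau I_i)+2\diam x(I_i)+\diam x(\tau^{-1}I_i).
\]
Sum over~$i$ and apply~\eqref{eqpack} to the three packings $(\tau I_i)$, $(I_i)$ and $(\tau^{-1}I_i)$. This gives $N|\eps|\,c_g<16\pi N$.
\end{proof}

\subsection{A single angle detects the singularities}

By Lemma~\ref{lempath}, part~(ii) of Theorem~\ref{thmmain} reduces to the proposition below. The idea is that a gain in the radius at one angle gives regularity in a complex neighbourhood of that angle, and Corollary~\ref{corlocal} then spreads it around the circle. (For earlier uses of potential theory in the parameter of a small divisor problem, see \cite{PM}.)

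\begin{prop}\label{propradius}
Let $U=\sum a_k(\eps-c)^k$ be an element obtained by continuation of the Lindstedt series along a KAM path. Then $E(U)$ is polar.
\end{prop}

\begin{proof}
Put $R=R(U)$, which is finite by part~(i), and write $u(\theta,\eps)$ for the sum of~$U$. Choose $\eta>0$ such that $U$ has a positive radius of convergence in~$\B_\eta$. The functions $\ph_k=\frac1k\log|a_k|$, $k\ge1$, are periodic, subharmonic and uniformly bounded above on~$S_\eta$. Define $\ph$ and~$\ph^*$ as in Theorem~\ref{thmHBC}.

The radius of convergence of $U(\theta)$ is $\ee^{-\ph(\theta)}$, and $\ph=\ph^*$ outside a polar set. It is therefore enough to prove that $\ph^*\ge-\log R$ on~$\R$. Suppose, on the contrary, that
\begin{equation}\label{eqcontra}
\ph^*(\theta_0)<-\log R\qquad\text{for some }\theta_0\in\R.
\end{equation}

\medskip\noindent\emph{First step: regularity near $\theta_0$.}
By upper semicontinuity, there is $\sigma\in(0,\eta)$ such that $\ph\le-\log R$ on $D(\theta_0,\sigma)$. By Theorem~\ref{thmHBC}(ii), the series~$U$ converges locally uniformly on $D(\theta_0,\sigma)\times D(c,R)$. Thus, for every $\eps\in D(c,R)$, the solution $u(\cdot,\eps)$ extends holomorphically from $(\theta_0-\sigma,\theta_0+\sigma)$ to $D(\theta_0,\sigma)$. Note that $\sigma$ does not depend on~$\eps$.

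\medskip\noindent\emph{Second step: a bound on a whole strip.}
Fix $r\in(0,R)$ with $r\neq|c|$. On the circle $|\eps-c|=r$, the modulus $|\eps|$ is bounded below. So Corollary~\ref{corlocal} gives a constant~$M_r$ such that
\[
|\hat u_n(\eps)|\le M_r\,\ee^{-\sigma|n|},\qquad n\in\Z,\quad|\eps-c|=r.
\]
The $k$th Taylor coefficient of~$\hat u_n$ at~$c$ is the $n$th Fourier coefficient of~$a_k$. By Cauchy's inequality, its modulus is at most $M_r\ee^{-\sigma|n|}r^{-k}$. Summing the Fourier series, we obtain
\[
\sup_{S_{\sigma/2}}|a_k|\le M_r\,r^{-k}\sum_{n\in\Z}\ee^{-\sigma|n|/2}.
\]
Hence $\ph\le-\log r$ on~$S_{\sigma/2}$. Letting $r\to R$, we conclude that $\ph^*\le-\log R$ on~$S_{\sigma/2}$.

\medskip\noindent\emph{Third step: a larger radius.}
By~\eqref{eqcontra} and the maximum principle, $\ph^*<-\log R$ everywhere on~$S_{\sigma/2}$. The function~$\ph^*$ is periodic and upper semicontinuous, so there is $R_1>R$ such that $\ph^*\le-\log R_1$ on~$S_{\sigma/3}$.

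Take $R_2\in(R,R_1)$. By Theorem~\ref{thmHBC}(ii) and periodicity, $|a_k|\le R_2^{-k}$ on~$S_{\sigma/4}$ for all large~$k$. So $U$ converges in~$\B_{\sigma/4}$ on $D(c,R_2)$, which contradicts the definition of~$R$.
\end{proof}

This completes the proof of Theorem~\ref{thmmain}, and with it that of Theorem~\ref{thmintro1}.

\end{document}
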